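\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\tu}{\tilde u}
\newcommand{\tz}{\tilde z}
\renewcommand{\Re}{\operatorname{Re}}

\title[Exponential mixing for KdV with space-time white noise]{Exponential mixing for the weakly damped KdV equation with space-time white noise}
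\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that white noise is the only invariant measure of the weakly damped Korteweg--de Vries equation on the circle, driven by additive space-time white noise. For every damping coefficient $\gamma>0$ and every initial datum in $H^s$, with $s$ slightly below $-\frac12$, the law of the solution converges to white noise at any exponential rate smaller than $\gamma$. In $L^2$ of the invariant measure the rate is exactly $\gamma$. The proof combines an asymptotic coupling with normal form reductions, which we perform after a Gardner transformation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the weakly damped stochastic Korteweg--de Vries equation (KdV) on the circle $\T=\mathbb R/2\pi\mathbb Z$,
\begin{equation}\label{SKdV}
\begin{cases}
du+(\dx^3u-6u\dx u+\gamma u)\,dt=\sigma\,dW,\\
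u|_{t=0}=\uin .
\end{cases}
\end{equation}
Here $\gamma,\sigma>0$, the unknown $u$ is real with mean zero, and $W$ is a cylindrical Wiener process on the mean-zero subspace of $L^2(\T)$. Thus the force is white in both space and time.

Let $\mu_\vartheta$ denote mean-zero white noise of variance $\vartheta$, that is, the centered Gaussian measure whose covariance is $\vartheta$ times the identity. The KdV flow preserves $\mu_\vartheta$ \cite{QV,Oh1}, while the damping and the force alone drive every state to
\[
\mu:=\mu_{\sigma^2/2\gamma}.
\]
So \eqref{SKdV} describes KdV in contact with a heat bath, and the basic question is whether it returns to equilibrium from every initial state. There are two difficulties. Solutions belong to $H^s(\T)$ only for $s<-\frac12$, where $u^2$ is undefined and the KdV flow is not uniformly continuous \cite{CCT}. Moreover, the damping has no smoothing effect.

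Ergodicity is known for more regular forces. For spatially smooth noise, Glatt-Holtz, Martinez, and Richards \cite{GMR} proved uniqueness of the invariant measure when enough modes are forced, and exponential mixing when $\gamma$ is large. Chen, Xiang, Zhang, and Zhao \cite{CXZZ} obtained exponential mixing in $L^2(\T)$ for a bounded, localized noise. For space-time white noise, the known results concern the Cauchy problem. After the work of de Bouard, Debussche, and Tsutsumi \cite{BDT} on slightly smoother noise, Oh \cite{Oh2} constructed local solutions of the undamped equation. Oh, Quastel, and Sosoe \cite{OQS} extended them globally for white noise initial data. As far as we know, the uniqueness of the invariant measure of \eqref{SKdV} has remained open for every value of $\gamma$.

\subsection{Main result}

Let $\HH^s$ be the space of real, mean-zero elements of $H^s(\T)$. As in the deterministic theory \cite{KT}, a solution of \eqref{SKdV} is understood as the limit of classical solutions with regularized data and noise. Proposition~\ref{prop:wp} shows that, for $s$ as below, this limit exists for all $\uin\in\HH^s$ and all times, and that it defines a Markov semigroup $P_t\varphi(\uin)=\E\,\varphi(u(t))$.

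\begin{theorem}\label{thm:main}
Let $\gamma,\sigma>0$ and $0<\eps\le10^{-3}$. Put $s=-\frac12-\eps$ and $s_0=-\frac12-5\eps$. Then $\mu$ is the only invariant probability measure of \eqref{SKdV} on $\HH^s$. Moreover, the following hold.

\smallskip\noindent
\textup{(i)} For every $\gamma'<\gamma$ there are $C,k>0$ such that
\[
\Big|\E\,\varphi(u(t))-\int\varphi\,d\mu\Big|\le C\big(1+\|\uin\|_{H^s}\big)^{k}e^{-\gamma't}
\]
for all $\uin\in\HH^s$, all $t\ge0$, and all $1$-Lipschitz functions $\varphi:\HH^{s_0}\to\mathbb R$.

\smallskip\noindent
\textup{(ii)} The norm of $P_t$ on the mean-zero subspace of $L^2(\mu)$ equals $e^{-\gamma t}$.
\end{theorem}

Part (i) is a bound on the Wasserstein distance between the law of $u(t)$ and $\mu$. It allows any rate below that of the linear equation, however weak the damping or strong the noise.

\subsection{The normal form method for the stochastic KdV}

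On each ball of $\HH^s$ we construct a change of variable $z=u+G(u)$, close to the identity, which turns KdV into
\begin{equation}\label{intro:nf}
\partial_tz_n=i\Big(n^3-\frac{6|z_n|^2}{n}\Big)z_n+E_n(u).
\end{equation}
Both $G$ and $E$ are smoothing, with bounds that are polynomial in the radius of the ball. The identity behind \eqref{intro:nf} holds at each fixed time, so it can be combined with It\^o's formula.

Differentiation by parts \cite{BIT} applied to KdV itself brings back the undefined product $u^2$ at every step. We therefore begin with the Gardner transformation \cite{MGK}, which leads to a renormalized modified KdV equation. On the line, Chapouto, Correia, and Ramos \cite{CCR} remove the same kind of interaction by a gauge transform obtained from infinitely many reductions. After the transformation, two reductions are enough. For these we follow Kwon and Oh \cite{KO}, and we split the interactions according to the size of their modulation as in \cite{GKO,MY}. Normal forms have been applied to the stochastic KdV with $L^2$-valued noise in \cite{GOSW}.

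The cubic term in \eqref{intro:nf} is not Lipschitz on $\HH^s$. It does not change $|z_n|^2$, a fact exploited for modified KdV in \cite{NTT}. We therefore measure the distance between two solutions through both $z_n-\tz_n$ and $|z_n|^2-|\tz_n|^2$. In this metric, high frequencies contract at a rate close to $\gamma$. Low frequencies are matched by shifting the noise, as in the asymptotic coupling method \cite{HMS,BKS,GMR}.

This yields an inequality of Doeblin--Fortet type \cite{ITM}. Instead of concluding with a Harris theorem, which gives an unspecified rate, we combine the inequality with the spectral gap of the Ornstein--Uhlenbeck semigroup in $L^2(\mu)$.

\subsection{Comments and remarks}

Convergence in total variation is false. If $\uin=0$, then by Proposition~\ref{prop:inv} the law of $u(t)$ is a white noise of smaller variance than $\mu$, and so it is singular to $\mu$ for every $t$. The lack of smoothing is also the main issue for damped wave and beam equations with space-time white noise, whose unique ergodicity was proved by Tolomeo \cite{Tol} and by Forlano and Tolomeo \cite{FT}. In those equations the nonlinearity carries no derivative.

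Our a priori bound is built on the low regularity conservation laws of Killip, Vi\c{s}an, and Zhang \cite{KVZ}, in an equivalent form given by the Gardner transformation. Adapting these laws to a white noise force was proposed in \cite[Section~1]{OQS}. The splitting that we use to prove the invariance of $\mu$ also appears there, as a heuristic.

We have not optimized the range of $\eps$. We do not treat all data in $H^{-1}(\T)$, nor the endpoint $\gamma'=\gamma$ in (i).

\subsection{Organization of the paper}

Section~\ref{sec:nf} derives the normal form equation, and Section~\ref{sec:multi} proves the multilinear estimates behind it. Section~\ref{sec:strong} gives the a priori bound, and Section~\ref{sec:weak} the estimate for differences. In Section~\ref{sec:rough} we pass to rough solutions. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\subsection{Notation}

The circle carries the normalized Lebesgue measure. We write $f=\sum f_ne^{inx}$, $\jb n=\max(1,|n|)$, and $\|f\|_a^2=\sum\jb n^{2a}|f_n|^2$, and we use the same norms for sequences. The projection onto $|n|\le N$ is $\Pi_N$, and $\Pi_N^\perp=1-\Pi_N$. Besides $s$ and $s_0$, we use the exponents
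\[
\delta=6\eps,\qquad r=-\tfrac12-\delta=s_0-\eps,\qquad r_+=-\tfrac12+\delta .
\]
Constants may depend on $\gamma,\sigma,\eps$. We write $W=\sum_e\beta_e\,e$, where $e$ runs over the functions $\sqrt2\cos nx$, $\sqrt2\sin nx$, $n\ge1$, and the $\beta_e$ are independent Brownian motions. Note that $\sum_e\|e\|_s^2<\infty$.

Let $\KK(u)=-\dx^3u+6u\dx u$. The \emph{regularized equation} is
\begin{equation}\label{reg}
du=(\KK(u)-\gamma u+h)\,dt+\sigma\,\Pi_M\,dW,\qquad M<\infty,
\end{equation}
with smooth data. Here $h=0$, except in the coupling argument, where $h$ is a linear feedback acting on finitely many modes. We rely on three known facts.
\begin{itemize}
\item[(F1)] Equation \eqref{reg} has a unique global smooth solution, which is a measurable function of the datum and the noise; see \cite{GMR}.
\item[(F2)] The flow of $\partial_tu=\KK(u)$ extends to a continuous flow $\mathcal S_t$ on $\HH^a$ for $-1\le a\le0$ \cite{KT}.
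\item[(F3)] The maps $\mathcal S_t$ preserve $\mu_\vartheta$ for every $\vartheta\ge0$ \cite{QV,Oh1}; see also \cite[Section~1.2]{OQS}.
\end{itemize}

\section{The normal form equation}\label{sec:nf}

\subsection{The Gardner transformation}

For $\kappa\ge1$ put $|u|_\kappa=\|(\dx+2\kappa)^{-1}u\|_0$. We also set
\[
\MM(q)=-\dx^3q+6\Big(q^2-\int_\T q^2\Big)\dx q .
\]

\begin{lemma}\label{lem:gardner}
There is $c_0>0$ such that, for complex mean-zero $u$ with $|u|_\kappa<c_0\kappa^{1/2}$, the equation
\begin{equation}\label{gardner}
\dx v+2\kappa v+v^2=u
\end{equation}
has a unique solution with $\|v\|_0\le2|u|_\kappa$. It depends holomorphically on $u$, and
\begin{equation}\label{Ikappa}
I_\kappa(u):=\int_\T v^2=\sum_n\frac{u_nu_{-n}}{n^2+4\kappa^2}+O\big(\kappa^{-1/2}|u|_\kappa^3\big).
\end{equation}
If $u$ is smooth and real, then so is $q(u):=\kappa+v$, and
\[
Dq(u)\KK(u)=\MM(q),\qquad DI_\kappa(u)\KK(u)=0 .
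\]
\end{lemma}

\begin{proof}
The Fourier coefficients of $fg$ are bounded by $\|f\|_0\|g\|_0$, so $|fg|_\kappa\lesssim\kappa^{-1/2}\|f\|_0\|g\|_0$. The contraction principle applied to $v=(\dx+2\kappa)^{-1}(u-v^2)$ gives the solution, its holomorphy, and \eqref{Ikappa}.

Let $u$ be smooth and real. Then $v$ is real, and it is smooth by \eqref{gardner}. We have $\dx q+q^2=u+\kappa^2$, and hence $\int q^2=\kappa^2$. Differentiating this equation in $u$ and using Miura's identity, we get
\[
(\dx+2q)\,Dq(u)\KK(u)=\KK(u)=(\dx+2q)\,\MM(q).
\]
For small $c_0$ we have $\int q>0$, so $\dx+2q$ is injective on periodic functions. This proves the first identity. The second follows from $I_\kappa=-2\kappa\int v$ and $\int\MM(q)=0$.
\end{proof}

\subsection{Two normal form reductions}

A \emph{multiplier} $\mathfrak a(n_1,\dots,n_k)$ defines the $k$-linear operator whose $n$th Fourier coefficient is
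\[
\sum_{n_1+\dots+n_k=n}\mathfrak a(n_1,\dots,n_k)\,(f_1)_{n_1}\cdots(f_k)_{n_k}.
\]
We always write $n=n_1+\dots+n_k$, and $L$ denotes the dyadic number with $L\le\max_j\jb{n_j}<2L$. When all the arguments equal $q$, we write only one of them. Let
\[
\Phi(n_1,n_2,n_3)=n^3-n_1^3-n_2^3-n_3^3=3(n_1+n_2)(n_1+n_3)(n_2+n_3).
\]
Separating the terms with $\Phi=0$ gives
\[
\MM(q)=-\dx^3q+\RR(q)+\NN(q),\qquad \RR(q)_n=-6in\,q_n^2q_{-n},
\]
where $\NN$ has the multiplier $2in\ind_{\Phi\ne0}$.

If $B$ has the multiplier $\mathfrak a$, then $DB(q)[-\dx^3q]+\dx^3B(q)$ has the multiplier $-i(n^3-\sum n_j^3)\mathfrak a$. So we remove $\NN$ with the operator $B_3$ whose multiplier is $2n\Phi^{-1}\ind_{\Phi\neq0}$. This produces the quintic term $3B_3(\NN(q),q,q)$, with multiplier
\[
\mf=\frac{12i\,nm}{\Phi(m,n_4,n_5)}\,\ind_{\Phi(m,n_4,n_5)\ne0}\,\ind_{\Phi(n_1,n_2,n_3)\ne0},\qquad m=n_1+n_2+n_3 .
\]
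Its modulation is
\[
\Psi=n^3-\sum_{j=1}^5n_j^3=\Phi(n_1,n_2,n_3)+\Phi(m,n_4,n_5).
\]
Let $\QQ$ be the almost resonant part, with multiplier $\mf\ind_{|\Psi|\le L^{21/20}}$. We remove the rest with the operator $B_5$ whose multiplier is $\mf(i\Psi)^{-1}\ind_{|\Psi|>L^{21/20}}$. For $B=B_3+B_5$ and smooth $q$ we obtain
\begin{equation}\label{mkdvnf}
\MM(q)+DB(q)\MM(q)=-\dx^3\big(q+B(q)\big)+\RR(q)+\EE(q),
\end{equation}
where
\[
\EE(q)=3B_3(\RR(q),q,q)+\QQ(q)+DB_5(q)\big[\RR(q)+\NN(q)\big].
\]
The multipliers of $B_3$ and $B_5$ are real and even, so $B$ maps real functions to real functions. The next lemma is proved in Section~\ref{sec:multi}.

\begin{lemma}\label{lem:BE}
The maps $B:H^{\frac12-\delta}\to H^1$ and $\EE:H^{\frac12-\delta}\to H^{\frac12+\delta}$ are continuous polynomials. For $L_0\ge1$,
\[
\|B(q)-B(\Pi_{L_0}q)\|_1\lesssim L_0^{-1/4}\big(1+\|q\|_{\frac12-\delta}\big)^5 .
\]
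\end{lemma}

\subsection{The normal form for KdV}

\begin{proposition}\label{prop:nf}
There is $A\ge1$ such that for every large $R$ there are smooth maps $G,E$ from $\{u\in\HH^r:\|u\|_r<2R\}$ to $\HH^{r_+}$ with the following properties. If $\|u\|_r\le R$ and $0\le k\le3$, then
\begin{equation}\label{GE}
\|D^kG(u)\|\le R^{-3},\qquad\|D^kE(u)\|\le R^A .
\end{equation}
If in addition $u$ is smooth and $z=u+G(u)$, then
\begin{equation}\label{nf}
\big(\KK(u)+DG(u)\KK(u)\big)_n=i\Big(n^3-\frac{6|z_n|^2}n\Big)z_n+E_n(u),\qquad n\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
Take $\kappa=R^{14}$ and $L_0=\kappa^{28}$. Let $u$ be complex, with mean zero and $\|u\|_r<2R$. Then $|u|_\kappa\lesssim R\kappa^{-\frac12+\delta}$, so Lemma~\ref{lem:gardner} applies and $\|v\|_0\le2$. Since $v^2$ has bounded Fourier coefficients, the function $y=u-v^2=(\dx+2\kappa)v$ satisfies $\|y\|_r\lesssim R$. Consequently
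\[
\|q\|_{\frac12-\delta}\lesssim\kappa,\qquad
\|v^2\|_0\lesssim\|v\|_{\frac14}^2\lesssim R^2\kappa^{-\frac12+2\delta}\le R^{-4}.
\]
Put $\tilde B(q)=B(q)-B(\Pi_{L_0}q)$, and define $z$ with mean zero by
\[
z_n=(in+2\kappa)\big(q+\tilde B(q)\big)_n,\qquad n\ne0 .
\]
By Lemma~\ref{lem:BE}, $z-y$ has size $O(R^{-4})$ in $L^2$. Hence so does $G(u):=z-u$.

The identity \eqref{mkdvnf} remains true with $\tilde B$ in place of $B$, provided that $\EE$ is replaced by
\[
\tilde\EE(q)=\EE(q)-\dx^3B(\Pi_{L_0}q)-DB(\Pi_{L_0}q)\Pi_{L_0}\MM(q).
\]
The new terms involve only frequencies $O(L_0)$, so $\|\tilde\EE(q)\|_{\frac12+\delta}$ is bounded by a power of $R$. Since $q_n=y_n/(in+2\kappa)$ for $n\neq0$, Lemma~\ref{lem:gardner} now gives \eqref{nf} with
\[
E_n=(in+2\kappa)\tilde\EE_n+6i\Big(\frac{z_n^2z_{-n}}n-\frac{n\,y_n^2y_{-n}}{n^2+4\kappa^2}\Big).
\]
We have $|y_n|+|z_n|\lesssim R|n|^{\frac12+\delta}$. Therefore the last term is bounded by a constant times
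\[
R^2|n|^{2\delta}\big(|z_n-y_n|+|z_{-n}-y_{-n}|+\kappa^2n^{-2}|y_n|\big),
\]
whose $H^{r_+}$ norm is bounded by a power of $R$. Thus $G$ and $E$ are bounded holomorphic maps on the complex ball, and Cauchy's estimates give \eqref{GE}.
\end{proof}

\subsection{The stochastic equation}

Let $u$ solve \eqref{reg}. As long as $\|u\|_r\le R$, It\^o's formula gives
\begin{equation}\label{snf}
dz_n=\big(\bb_n(u)+(h+DG(u)h)_n\big)\,dt+\Sigma_n(u)\cdot d\beta,
\end{equation}
where
\begin{align*}
\bb_n(u)&=i\big(n^3-6|z_n|^2/n\big)z_n-\gamma z_n+F_n(u),\\
F(u)&=E(u)+\gamma\big(G(u)-DG(u)u\big)+\frac{\sigma^2}2\sum_eD^2G(u)[e,e],\\
\Sigma_n(u)&=\sigma\big((e+DG(u)e)_n\big)_e\in\ell^2 .
\end{align*}
Here $e$ runs over the basis functions of frequency at most $M$. The coefficients also make sense for $M=\infty$. We write $\Delta f=f(u)-f(\tu)$. By \eqref{GE}, uniformly in $M\le\infty$ and in $\|u\|_r,\|\tu\|_r\le R$,
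\begin{gather}
\|F\|_{r_+}\lesssim R^A,\qquad|\Sigma_n|\lesssim|n|^{\frac12-\delta},\qquad\sum_{|n|>N}|n|^{2s}|\Sigma_n|^2\lesssim N^{-2\eps},\label{Fbound}\\
\|\Delta F\|_{r_+}+\|\Delta\Sigma\|_{r_+}\lesssim R^A\|u-\tu\|_r .\label{Flip}
\end{gather}

\section{The multilinear estimates}\label{sec:multi}

In this section $\|\mathfrak a\|$ denotes the norm, from $(H^{1/2})^k$ to $H^{1/2}$, of the operator with multiplier $|\mathfrak a|$. We write $X\lessapprox Y$ if $X\le C_\eta L^\eta Y$ for every $\eta>0$. A multiplier has \emph{order} $\nu$ if its restriction to each dyadic value of $L$ has norm $\lessapprox L^\nu$.

Since $\sum_{|n|<2L}|f_n|\lessapprox\|f\|_{1/2}$, Young's inequality shows that bounded multipliers have order $0$. By summing over $L$, we see that a multiplier of order $\nu$ maps $H^{a_1}\times\dots\times H^{a_k}$ to $H^{a_0}$ whenever
\begin{equation}\label{mapping}
a_1,\dots,a_k\le\tfrac12\le a_0\qquad\text{and}\qquad\nu+\sum_{j=0}^k\big|a_j-\tfrac12\big|<0 .
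\end{equation}

\begin{lemma}\label{lem:tri}
Restrict the trilinear multipliers below to a fixed $L$ and to $K\le|n|<2K$. Then
\[
\|n\|\lessapprox K^2L^{-1},\qquad\big\|n\Phi^{-1}\ind_{\Phi\ne0}\big\|\lessapprox KL^{-2}.
\]
\end{lemma}

\begin{proof}
The first bound is clear if $K\ge L/10$. Otherwise two of the inputs have frequency $\sim L$. By the embedding $\ell^2*\ell^2*\ell^1\subset\ell^\infty$, each output coefficient is then $\lessapprox KL^{-1}\prod\|f_j\|_{1/2}$. There are $O(K)$ such coefficients, and the bound follows.

For the second bound, let $1\le a\le b\le c$ be the three numbers $|n_i+n_j|$ in increasing order. Each of $2|n|$, $2|n_1|$, $2|n_2|$, $2|n_3|$ has the form $|c\pm b\pm a|$. In particular $c\ge2L/3$. If $b>L/10$, then $|n/\Phi|\lesssim KL^{-2}$ and we are done. If $b\le L/10$, then $n$ and all the $n_j$ have size $\sim L$, and $|n/\Phi|\lesssim(ab)^{-1}$. For fixed $n$ this is square summable, so by Cauchy--Schwarz the operator is bounded from $(L^2)^3$ to $L^2$. The Sobolev weights contribute $L^{1/2}L^{-3/2}\sim KL^{-2}$.
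\end{proof}

\begin{lemma}\label{lem:count}
Let $|k|\ge\frac12L^{19/20}$, and let $J$ be an interval of length $2L^{21/20}$. Let $S$ be the set of triples $(k_1,k_2,k_3)$ with sum $k$ such that $|k_j|<2L$ for all $j$, $\Phi(k_1,k_2,k_3)\in J$, and $|k_j|\ge L^{1/4}$ for at least two $j$. Then
\begin{equation}\label{CS}
\sum_S\prod_{j=1}^3|(f_j)_{k_j}|\lessapprox L^{-1/10}|k|^{-1/2}g_k,\qquad
g_k^2:=\sum_{k_1+k_2+k_3=k}\ \prod_{j=1}^3\jb{k_j}|(f_j)_{k_j}|^2 .
\end{equation}
Here $g$ does not depend on $J$, and $\|g\|_{\ell^2}=\prod\|f_j\|_{1/2}$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz it suffices to show that
\[
\sum_S\frac{|k|}{\jb{k_1}\jb{k_2}\jb{k_3}}\lessapprox L^{-1/5}.
\]
We may assume $|k_1|\ge|k_2|\ge|k_3|$, so that $|k_1|\ge|k|/3$ and $|k_2|\ge L^{1/4}$. We have
\[
\Phi=3(k-k_3)(k-k_2)(k_2+k_3).
\]
A monic quadratic takes values in a given interval of length $l$ at $O(1+\sqrt l)$ integers. So for fixed $k_3\neq k$ there are $O\big(1+L^{21/40}|k-k_3|^{-1/2}\big)$ possible values of $k_2$.

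If $|k_3|\le|k|/2$, this number is $O(L^{1/20})$, and the contribution is $O(L^{1/20-1/4}\log 2L)$. If $|k_3|>|k|/2$, each term is $O(|k|^{-2})=O(L^{-19/10})$. There are $O(L^{61/40})$ such terms, including those with $k_3=k$, so they contribute $O(L^{-3/8})$.
\end{proof}

\begin{lemma}\label{lem:quintic}
The multiplier $\mf$ has order $0$. The polynomial $\QQ(q)$ can be represented by a multiplier of order $-\frac1{20}$.
\end{lemma}

\begin{proof}
Fix $L$, which we may assume large. Let $L_1$ and $L_2$ be the dyadic sizes of the triples $(n_1,n_2,n_3)$ and $(m,n_4,n_5)$, and let $|m|\sim K_1$ and $|n|\sim K_2$. Then
\[
L\sim\max(L_1,L_2),\qquad K_1\lesssim\min(L_1,L_2),\qquad K_2\lesssim L_2 .
\]
By Lemma~\ref{lem:tri}, the corresponding piece of $\mf$ has norm
\begin{equation}\label{piece}
\lessapprox\frac{K_1^2}{L_1}\cdot\frac{K_2}{L_2^2}\lesssim\frac{\min(K_1,K_2)}L .
\end{equation}
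There are $O(\log^4L)$ pieces, so $\mf$ has order $0$.

From now on $|\Psi|\le L^{21/20}$. By \eqref{piece} we may also assume that $|m|,|n|\ge L^{19/20}$. We call a frequency \emph{low} if its size is less than $L^{1/4}$.

\smallskip\noindent
\textbf{Case 1:} at most one of $n_1,n_2,n_3$ is low.

For fixed $(m,n_4,n_5)$, the number $\Phi(n_1,n_2,n_3)$ lies in an interval of length $2L^{21/20}$. We apply \eqref{CS} with $k=m$. It remains to apply the trilinear operator with multiplier $|nm/\Phi(m,n_4,n_5)|$ to $(|m|^{-1/2}g_m)_m$, $f_4$, and $f_5$. This multiplier has order $0$ by Lemma~\ref{lem:tri}. So this case has order $-\frac1{10}$.

\smallskip
By symmetry we may now assume that $n_2$ and $n_3$ are low. Then $n_1$ is not.

\smallskip\noindent
\textbf{Case 2:} at least one of $n_4,n_5$ is not low.

Since $n_2+n_3\ne0$, we have $|\Phi(n_1,n_2,n_3)|\gtrsim m^2\ge L^{19/10}$. The bound on $\Psi$ then forces $|\Phi(m,n_4,n_5)|\gtrsim m^2$, and so $|\mf|\lesssim L^{1/20}$. For fixed $(n,n_2,n_3)$, the difference $\Psi-\Phi(n_1,n_4,n_5)$ is constant. We apply \eqref{CS} to $(n_1,n_4,n_5)$ with $k=n-n_2-n_3$, noting that $|k|\sim|n|$. Then we sum over $n_2,n_3$ by Young's inequality. This case has order $\frac1{20}-\frac1{10}=-\frac1{20}$.

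\smallskip\noindent
\textbf{Case 3:} $n_2,\dots,n_5$ are all low.

Here $\Psi=n^3-n_1^3+O(L^{3/4})$ and $L\le|n_1|<2L$. Hence $|\Psi|\le L^{21/20}$ holds if and only if $n=n_1$, and the lower bounds on $|m|$ and $|n|$ are automatic. So the remaining frequencies range over all low quadruples with
\[
n_2+n_3=-(n_4+n_5)\ne0 .
\]
As $m=n-n_4-n_5$, we find
\[
\mf=\frac{4i}{n_4+n_5}\Big(1-\frac{n_4n_5}{(n-n_4)(n-n_5)}\Big)=\frac{4i}{n_4+n_5}+O(L^{-3/2}).
\]
The exchange $(n_2,n_3)\leftrightarrow(n_4,n_5)$ preserves the range of summation and reverses the sign of the main term. That term therefore contributes nothing to $\QQ(q)$. The error has order $-\frac32$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:BE}]
By Lemmas~\ref{lem:tri} and~\ref{lem:quintic}, $B_3$ has order $-1$ and $B_5$ has order $-\frac{21}{20}$. For $a_0=1$ and $a_j=\frac12-\delta$, the sum in \eqref{mapping} is less than $-\frac14$ for both. This proves the claims about $B$, since $B(q)-B(\Pi_{L_0}q)$ contains only terms with $L>L_0/2$.

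Let $q\in H^{\frac12-\delta}$. Then $\RR(q)\in H^{\frac12-3\delta}$, because $|n||q_nq_{-n}|\le|n|^{2\delta}\|q\|_{\frac12-\delta}^2$. By the Sobolev product law,
\[
\RR(q)+\NN(q)=2\dx(q^3)-6\Big(\int_\T q^2\Big)\dx q\in H^{-\frac12-3\delta}.
\]
For the three terms of $\EE$, with $a_0=\frac12+\delta$, the sum in \eqref{mapping} is therefore
\[
-1+6\delta,\qquad-\tfrac1{20}+6\delta,\qquad-\tfrac1{20}+8\delta,
\]
respectively. All three are negative, as $\delta\le0.006$.
\end{proof}

\section{The a priori bound in the strong norm}\label{sec:strong}

\begin{proposition}\label{prop:V}
There is a smooth function $V$ on $\HH^s$, invariant under $\mathcal S_t$, such that
\[
\max(1,\|u\|_s)\le V(u)\lesssim(1+\|u\|_s)^4 .
\]
There is also $c>0$ such that, for all $p\ge1$ and uniformly in $M$, the solutions of \eqref{reg} with $h=0$ satisfy
\begin{equation}\label{moments}
\E\,V(u(t))^p\le e^{-cpt}V(\uin)^p+C_p,\qquad\E\sup_{t\le T}V(u(t))^p\le C_{p,T}V(\uin)^p .
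\end{equation}
\end{proposition}

\begin{proof}
Let $K\ge K_0$ be dyadic, with $K_0$ large. Summing over dyadic $\kappa$, put
\[
X_K(u)=\frac1K\sum_{\kappa\ge K}\kappa^{2s+2}|u|_\kappa^2\sim\frac1K\sum_n(|n|+K)^{2s}|u_n|^2,\qquad
J_K(u)=\frac1K\sum_{\kappa\ge K}\kappa^{2s+2}I_\kappa(u).
\]
Since $|u|_K\le2|u|_{2K}$, we have $2X_{2K}\le X_K\le10X_{2K}$.

On the complex ball $X_K<100$ we have $\kappa^{-1/2}|u|_\kappa\le10K^{-1/3}$ for all $\kappa\ge K$. So $J_K$ is holomorphic there. By \eqref{Ikappa} and Cauchy's estimates, for real $u$ with $X_K(u)\le40$, real $f$, and $k=0,1,2$,
\begin{equation}\label{JX}
\big|D^k(J_K-X_K)(u)[f,\dots,f]\big|\lesssim K^{-1/3}X_K(f)^{k/2}.
\end{equation}

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[30,\infty)$, and $\chi'>0$ in between. Define $\chi_K=\chi(J_K)$ where $X_K<40$, and $\chi_K=1$ where $X_K>31$. By \eqref{JX} the two definitions agree on the overlap. Put
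\[
V_1=K_0+\sum_{K\ge K_0}K\chi_K .
\]
This sum is locally finite. By Lemma~\ref{lem:gardner}, $DV_1(u)\KK(u)=0$ for smooth $u$. By (F2), $V_1$ is then invariant under $\mathcal S_t$.

Let $K(u)$ be the largest $K\geq K_0$ with $X_K(u)\ge2$, or $K_0$ if there is none. In the first case $2\le X_{K(u)}(u)<20$. In both cases $\chi_K(u)=0$ for $K\ge8K(u)$. It follows that $V_1\sim K(u)$. Moreover,
\[
K(u)\lesssim1+\|u\|_s^2\lesssim K(u)^3,
\]
where the second inequality comes from $X_{2K(u)}(u)<2$.

The derivatives of $\chi_K$ vanish unless $\frac34\le X_K\le31$, which holds for $O(1)$ values of $K$. For these values $DJ_K(u)u\ge1$, by \eqref{JX}. Since $\sum_eX_K(e)\lesssim K^{-1}$, we obtain
\[
DV_1(u)u\ge cV_1-C,\qquad\sum_e|D^2V_1[e,e]|\lesssim1,\qquad\sum_e|DV_1e|^2\lesssim V_1 .
\]
Take $V=CV_1^2$ with $C$ large. By It\^o's formula, the drift of $V^p$ is at most $-cpV^p+C_p$, for some $c>0$ independent of $p$. Its quadratic variation grows at a rate at most $C_pV^{2p}$. The first bound in \eqref{moments} follows from Gronwall's inequality, after localization. The second then follows from Doob's inequality.
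\end{proof}

\section{The difference estimate in a weak norm}\label{sec:weak}

Put $\ell_n=|n|^{-\frac12+2\eps}$, and define a metric on $\HH^s$ by
\[
\rho(u,\tu)^2=\sum_{n\ne0}|n|^{2s_0}\Big(|u_n-\tu_n|^2+\ell_n^2\big(|u_n|^2-|\tu_n|^2\big)^2\Big).
\]
Since $\ell_n|u_n|\le|n|^{3\eps}\|u\|_s$, we have
\begin{equation}\label{rho}
\|u-\tu\|_{s_0}\le\rho(u,\tu)\le\big(1+\|u\|_s+\|\tu\|_s\big)\|u-\tu\|_{s-\eps}.
\end{equation}

Suppose that $V(u),V(\tu)\le R$, and let $z,\tz$ be the variables of Proposition~\ref{prop:nf}. Then $\|z\|_s,\|\tz\|_s\le2R$. We set
\[
w=z-\tz,\qquad b_n=\ell_n\big(|z_n|^2-|\tz_n|^2\big),\qquad Y=(w,b),
\]
so that $\|Y\|_{s_0}=\rho(z,\tz)$. For large $R$,
\begin{equation}\label{equiv}
\tfrac12\rho(u,\tu)\le\|Y\|_{s_0}\le2\rho(u,\tu),\qquad\|u-\tu\|_r\le2\|w\|_r,\qquad\|Y\|_{s_0+\eps}\lesssim R^2 .
\end{equation}
The second bound follows from \eqref{GE}, and the third from $\ell_n(|z_n|+|\tz_n|)\lesssim R|n|^{3\eps}$. For the first, write $|z_n|^2-|u_n|^2=2\Re(\overline{u_n}G_n)+|G_n|^2$ and use $\ell_n|G_n|\le R^{-3}$. This gives
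\[
|\rho(z,\tz)-\rho(u,\tu)|\lesssim R^{-3}\|u-\tu\|_{s_0}+R\|\Delta G\|_{s_0+3\eps}\lesssim R^{-2}\rho(u,\tu).
\]

\begin{lemma}\label{lem:diff}
Let $0<\gamma_1<\gamma$, let $R$ be large, and put $\Gamma=R^{2A+3}$. Let $u$ satisfy \eqref{snf} with $h=0$, and let $\tu$ satisfy \eqref{snf} with the same noise and a force $h$. The following hold as long as $V(u),V(\tu)\le R$.

\smallskip\noindent
\textup{(a)} If $h=0$, then for every $N$ the drift of $\|\Pi_NY\|_{s_0}^2$ is at most $\Gamma\|Y\|_{s_0}^2$.

\smallskip\noindent
\textup{(b)} Let $N=\lceil\Gamma^{1/\eps}\rceil$ and $h=\Gamma\,\Pi_N(u-\tu)$. Whenever $N^{7\eps}\|Y\|_{s_0}\le\frac12$, the drift of $\|Y\|_{s_0}^2$ is at most $-2\gamma_1\|Y\|_{s_0}^2$.
\end{lemma}

\begin{proof}
Let first $h=0$, and write $\omega_n=n^3-6|z_n|^2/n$. From \eqref{snf},
\begin{align*}
dw_n&=\big((i\omega_n-\gamma)w_n+f_n\big)dt+g_n\cdot d\beta,\\
db_n&=\big(-2\gamma b_n+f_n'\big)dt+g_n'\cdot d\beta,
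\end{align*}
where
\begin{align*}
f_n&=-\frac{6i\,\tz_n}{n\ell_n}\,b_n+\Delta F_n,&
f_n'&=2\ell_n\Re\big(\overline{w_n}F_n(u)+\overline{\tz_n}\Delta F_n\big)+\ell_n\Delta|\Sigma_n|^2,\\
g_n&=\Delta\Sigma_n,&
g_n'&=2\ell_n\Re\big(\overline{w_n}\Sigma_n(u)+\overline{\tz_n}\Delta\Sigma_n\big).
\end{align*}
The weight $\ell_n$ was chosen so that each coupling between $w$ and $b$ gains a power of $|n|$. Indeed, by \eqref{Fbound},
\[
\frac{|\tz_n|}{|n|\ell_n}\lesssim R|n|^{-\eps},\qquad
\ell_n\big(|F_n|+|\Sigma_n|\big)\lesssim R^A|n|^{-\eps},\qquad
\ell_n|\tz_n|\lesssim R|n|^{3\eps}.
\]
Together with \eqref{Flip} and \eqref{equiv}, this gives
\[
\|(f,f',g,g')\|_{s_0}\lesssim R^{A+1}\|Y\|_r .
\]
The real number $\omega_n$ drops out of the equation for $|w_n|^2$, and (a) follows. By Young's inequality, we also see that the drift of $\|Y\|_{s_0}^2$ is at most
\begin{equation}\label{free}
-(\gamma+\gamma_1)\|Y\|_{s_0}^2+\Gamma\|Y\|_r^2 .
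\end{equation}

Now let $h$ be as in (b). Then $h+DG(\tu)h=\Gamma(\Pi_Nw+\zeta)$, where
\[
\zeta=-\Pi_N\Delta G+DG(\tu)\Pi_N(u-\tu),\qquad\|\zeta\|_{r_+}\lesssim R^{-3}\|Y\|_r .
\]
The force adds to the drift of $\|Y\|_{s_0}^2$ the quantity
\[
-2\Gamma\sum_n|n|^{2s_0}\Re\Big[\big(\overline{w_n}+2\ell_nb_n\overline{\tz_n}\big)(\Pi_Nw+\zeta)_n\Big].
\]
The part containing $\zeta$ is $\lesssim\Gamma R\|Y\|_r\|\zeta\|_{s_0+4\eps}$, and so it is at most $\frac12\Gamma\|Y\|_r^2$. For the other part we use the identity $2\ell_n\Re(\overline{\tz_n}w_n)=b_n-\ell_n|w_n|^2$. For $|n|\le N$ we have $\ell_n|w_n|\le N^{7\eps}\|Y\|_{s_0}\le\frac12$. Hence this part is at most
\[
-2\Gamma\|\Pi_NY\|_{s_0}^2+\Gamma\sum_{|n|\le N}|n|^{2s_0}|b_n||w_n|\le-\tfrac32\Gamma\|\Pi_NY\|_{s_0}^2 .
\]
We add these bounds to \eqref{free} and use $\|Y\|_r^2\le\|\Pi_NY\|_{s_0}^2+N^{-2\eps}\|Y\|_{s_0}^2$. The total drift is at most $\big(-\gamma-\gamma_1+\frac32\Gamma^{-1}\big)\|Y\|_{s_0}^2$, which proves (b) for large $R$.
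\end{proof}

\section{Passage to rough solutions}\label{sec:rough}

\subsection{Convergence of approximations}

One lemma will cover both the regularized equation and a splitting scheme. Fix $T>0$ and $\uin\in\HH^s$. Consider adapted c\`adl\`ag processes $u^j:[0,T]\to\HH^s$ such that $t\mapsto V(u^j(t))$ is continuous, and let $\tau_R^j=T\wedge\inf\{t:V(u^j(t))\ge R\}$. We call the sequence \emph{consistent} if the following three conditions hold.
\begin{itemize}
\item The data $u^j(0)$ are deterministic and converge to $\uin$ in $\HH^s$.
\item The random variables $\sup_tV(u^j(t))$ are bounded in probability.
\item For every large $R$ and every $n$, the difference between $z_n^j=(u^j+G(u^j))_n$ and
\[
\hat z_n^j(t):=z_n^j(0)+\int_0^t\bb_n(u^j)\,dt'+\int_0^t\Sigma_n(u^j)\cdot d\beta
\]
tends to zero in probability, uniformly on $[0,\tau_R^j]$. Here the coefficients are those with $M=\infty$.
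\end{itemize}

\begin{lemma}\label{lem:consistent}
If $(u^j)$ and $(\tu^j)$ are consistent sequences for the same datum, then $\sup_{t\le T}\|u^j-\tu^j\|_{s_0}\to0$ in probability.
\end{lemma}

\begin{proof}
Fix $R$, $N$, and $0<\eta<1$. We stop when either process reaches $V=R$, or when $|z_n-\hat z_n|>\eta$ for one of the two processes and some $|n|\le N$. Let $\hat Y$ be defined like $Y$, but from the It\^o processes $\hat z_n$.

The drift of $\|\Pi_N\hat Y\|_{s_0}^2$ is a polynomial in the $\hat z_n$ and in the coefficients $\bb_n,\Sigma_n$ of the two processes. Replacing each $\hat z_n$ by $z_n$ changes it by at most $C_{R,N}\eta$, and produces the expression bounded in Lemma~\ref{lem:diff}(a). By the last bound in \eqref{equiv}, the drift is therefore at most
\[
\Gamma\|\Pi_N\hat Y\|_{s_0}^2+\theta,\qquad\theta=C_RN^{-2\eps}+C_{R,N}\eta .
\]
So the stopped process $e^{-\Gamma t}(\|\Pi_N\hat Y\|_{s_0}^2+\theta)$ is a nonnegative supermartingale. Its supremum exceeds $a>0$ with probability at most $(\|Y(0)\|_{s_0}^2+\theta)/a$. We let $j\to\infty$, $\eta\to0$, $N\to\infty$, and $R\to\infty$, in this order, and conclude by \eqref{equiv}.
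\end{proof}

\begin{proposition}\label{prop:wp}
For every $\uin\in\HH^s$ there is an adapted process $u\in C([0,\infty);\HH^s)$ with the following property. Whenever smooth data converge to $\uin$ in $\HH^s$ and $M\to\infty$, the solutions of \eqref{reg} with $h=0$ converge to $u$ in probability in $C([0,T];\HH^s)$, for every $T$.

The process $u$ satisfies \eqref{moments}. It satisfies \eqref{snf}, with $M=\infty$ and $h=0$, until $V(u)$ reaches $R$. These processes define a Feller Markov semigroup $P_t$ on $\HH^s$.
\end{proposition}

\begin{proof}
Any such sequence of regularized solutions is consistent. This follows from \eqref{moments}, \eqref{snf}, and \eqref{GE}, because $\sum_e\|\Pi_M^\perp e\|_r^2\to0$. Applying Lemma~\ref{lem:consistent} to pairs of subsequences, we see that the sequence converges in probability in $C([0,T];\HH^{s_0})$. The limit does not depend on the sequence.

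By \eqref{Fbound}, up to time $\tau_R^j$ both the drift and the rate of quadratic variation of $\|\Pi_N^\perp z^j\|_s^2$ are at most $C_RN^{-2\eps}$. Hence
\[
\E\sup_{t\le\tau_R^j}\|\Pi_N^\perp z^j\|_s^2\le\|\Pi_N^\perp z^j(0)\|_s^2+C_{R,T}N^{-\eps}.
\]
Also $\|\Pi_N^\perp G\|_s\le N^{-7\eps}$. So the high frequencies of $u^j$ are small uniformly in $j$, and the convergence holds in $C([0,T];\HH^s)$.

Now \eqref{moments} and \eqref{snf} pass to the limit. Let $P_t^M$ be the semigroup of \eqref{reg}. We have shown that $P_t^M\varphi(u^M)\to P_t\varphi(u)$ for bounded continuous $\varphi$, whenever smooth $u^M$ converge to $u$ in $\HH^s$. This gives the continuity of $P_t\varphi$ by a diagonal argument, and it lets us pass to the limit in the Markov property.
\end{proof}

\subsection{Invariance of white noise}

\begin{proposition}\label{prop:inv}
The law at time $T$ of the solution with initial law $\mu_\vartheta$ is $\mu_{\vartheta(T)}$, where
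\[
\vartheta(T)=e^{-2\gamma T}\vartheta+(1-e^{-2\gamma T})\frac{\sigma^2}{2\gamma}.
\]
In particular, $\mu$ is invariant. Moreover,
\begin{equation}\label{gap}
\|P_T\varphi\|_{L^2(\mu)}\le e^{-\gamma T}\|\varphi\|_{L^2(\mu)}\qquad\text{whenever }\int\varphi\,d\mu=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $t_i=iT/j$. Define $u^j$ by $u^j(0)=\uin$, by the Ornstein--Uhlenbeck equation $du^j=-\gamma u^j\,dt+\sigma\,dW$ on each interval $[t_{i-1},t_i)$, and by
\[
u^j(t_i)=\mathcal S_{T/j}\,u^j(t_i-).
\]
We claim that this sequence is consistent. The jumps preserve $V$, so the proof of \eqref{moments} applies to $u^j$.

Let $\bb_n^0(u)$ be the right-hand side of \eqref{nf}. It is bounded and Lipschitz in $\HH^r$ on $\{V\le R\}$. By (F2), it is the time derivative of $z_n$ along $\mathcal S_t$ on this set, also for rough data. Hence, for $t\le\tau_R^j$,
\[
z_n^j(t)-\hat z_n^j(t)=\sum_{t_i\le t}\int_0^{T/j}\bb_n^0\big(\mathcal S_{t'}u^j(t_i-)\big)\,dt'-\int_0^t\bb_n^0(u^j(t'))\,dt' .
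\]
Along $\mathcal S_t$, each coordinate of $z$ is Lipschitz in time, and $z$ stays bounded in $\HH^s$. By \eqref{equiv}, it follows that $\|\mathcal S_tu-u\|_r\to0$ as $t\to0$, uniformly on $\{V\le R\}$. Also, before $\tau_R^j$, the Ornstein--Uhlenbeck increments over one step have mean square $O(1/j)$ in $\HH^r$. So the difference above tends to zero in probability, uniformly in $t$, and the claim holds.

By Lemma~\ref{lem:consistent}, $u^j(T)\to u(T)$ in probability in $\HH^{s_0}$. Let $O_t$ be the Ornstein--Uhlenbeck semigroup and $U_t\varphi=\varphi\circ\mathcal S_t$. For bounded Lipschitz $\varphi$ on $\HH^{s_0}$, we have proved that
\[
(O_{T/j}U_{T/j})^j\varphi\to P_T\varphi\qquad\text{pointwise on }\HH^s .
\]
The Ornstein--Uhlenbeck equation takes $\mu_\vartheta$ to $\mu_{\vartheta(t)}$ in time $t$. With (F3), this proves the first assertion. On mean-zero functions in $L^2(\mu)$, the operator $U_t$ is an isometry by (F3), and $O_t$ has norm $e^{-\gamma t}$ by the Hermite expansion. This gives \eqref{gap} for bounded Lipschitz $\varphi$, and then in general by density.
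\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $0<\gamma'<\gamma$. Choose $\gamma_1<\gamma$ and $0<\alpha<1$ with $\alpha\gamma_1>\gamma'$. Choose $p\ge1$ with $cp\ge\gamma$, where $c$ is the constant in \eqref{moments}. Let $A'$ be such that the numbers in Lemma~\ref{lem:diff}(b) satisfy $\Gamma N\le R^{A'}$, and put
\[
\theta=\frac{1-\alpha}{2A'},\qquad p'=\frac2\theta .
\]
For $\varphi:\HH^s\to\mathbb R$ we define
\[
|\varphi|_*=\sup_u\frac{|\varphi(u)|}{V(u)^p},\qquad
[\varphi]=\sup_{u\ne\tu}\frac{|\varphi(u)-\varphi(\tu)|}{\big(V(u)+V(\tu)\big)^{p+p'}\rho(u,\tu)^\alpha}.
\]
Until the last subsection, $\varphi$ denotes a function for which both quantities are finite. By \eqref{rho}, such a function is continuous.

\subsection{The coupling}

\begin{lemma}\label{lem:DF}
There is $C_0$ such that, for every $T\ge1$ and some $C_T\ge1$,
\[
[P_T\varphi]\le C_0e^{-\alpha\gamma_1T}[\varphi]+C_T|\varphi|_* .
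\]
\end{lemma}

\begin{proof}
Take two distinct data $\uin,\tu_{\rm in}$. Write $\rho_0=\rho(\uin,\tu_{\rm in})$ and $U=V(\uin)+V(\tu_{\rm in})$. Let $c_1$ be a small constant. If $U^{p'}\rho_0^\alpha\ge c_1$, the required bound follows from $|P_T\varphi|_*\lesssim|\varphi|_*$. So assume that $U^{p'}\rho_0^\alpha<c_1$, and put $R=\rho_0^{-\theta}$. Then $R$ is large, and
\[
U\le R^{1/2},\qquad\Gamma N\le\rho_0^{-(1-\alpha)/2},\qquad N^{7\eps}\rho_0^{1/2}\le\tfrac12 .
\]
By Proposition~\ref{prop:wp} and \eqref{moments}, it suffices to treat smooth data and the regularized equation, uniformly in $M\ge N$.

Let $u$ solve \eqref{reg} with datum $\uin$ and $h=0$. Let $\tu$ solve \eqref{reg} with datum $\tu_{\rm in}$, the same noise, and $h=\Gamma\ind_{t<\tau}\Pi_N(u-\tu)$, where
\[
\tau=T\wedge\inf\big\{t:V(u)\ge R\ \text{ or }\ V(\tu)\ge R\ \text{ or }\ \|Y\|_{s_0}^2\ge\rho_0\big\}.
\]
By Lemma~\ref{lem:diff}(b) and \eqref{equiv},
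\begin{equation}\label{super}
\E\Big[e^{2\gamma_1(t\wedge\tau)}\|Y(t\wedge\tau)\|_{s_0}^2\Big]\le4\rho_0^2 .
\end{equation}
The force $h$ is bounded, and \eqref{super} gives
\[
\E\int_0^T\|h\|_0^2\,dt\lesssim\Gamma^2N^2\rho_0^2\le\rho_0^{1+\alpha}.
\]
As $N\le M$, we can absorb $h$ into the noise. By Girsanov's theorem and Pinsker's inequality, the law of the path $\tu$ is within $C\rho_0^{(1+\alpha)/2}$, in total variation, of the law of the solution with the same datum and $h=0$.

We now bound the probability that $\tau<T$. By \eqref{super}, $\|Y(\tau)\|_{s_0}^2\ge\rho_0$ has probability at most $4\rho_0$. By \eqref{moments} with exponent $p'$, a solution with $h=0$ reaches $V=R$ before time $T$ with probability at most $C_T(U/R)^{p'}\le C_T\rho_0$. The bound in total variation transfers this estimate to $\tu$. Altogether,
\[
\PP(\tau<T)\le C_T\rho_0^{(1+\alpha)/2}.
\]

On an extension of the probability space, choose $u'$ with law $P_T^M(\tu_{\rm in},\cdot)$ such that $\PP(u'\ne\tu(T))\le C\rho_0^{(1+\alpha)/2}$. Put
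\[
\Omega_1=\{\tau=T,\ u'=\tu(T)\},\qquad U_T=V(u(T))+V(u').
\]
Then
\[
|\E\varphi(u(T))-\E\varphi(u')|\le[\varphi]\,\E\big[U_T^{p+p'}\rho(u(T),\tu(T))^\alpha\ind_{\Omega_1}\big]+|\varphi|_*\,\E\big[U_T^p\ind_{\Omega_1^c}\big].
\]
By \eqref{moments}, $\E\,U_T^k\le C_kU^k$ for every $k\geq1$, uniformly in $T$. By H\"older's inequality, \eqref{equiv}, and \eqref{super}, the first expectation on the right is at most $C_0U^{p+p'}e^{-\alpha\gamma_1T}\rho_0^\alpha$. Since $(1+\alpha)/2>\alpha$, H\"older's inequality bounds the second by $C_TU^p\rho_0^\alpha$.
\end{proof}

\subsection{The rate of convergence}

\begin{lemma}\label{lem:compact}
For all $T\ge1$ and $\eta>0$,
\[
|P_T\varphi|_*\le2e^{-\gamma T}|\varphi|_*+\eta[\varphi]+C_{T,\eta}\|\varphi\|_{L^2(\mu)}.
\]
\end{lemma}

\begin{proof}
By \eqref{moments},
\[
P_T\big(V^p\ind_{V>R}\big)\le\min\big(e^{-\gamma T}V^p+C_p,\ CV^{p+1}/R\big).
\]
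For $R=R(T)$ large this is at most $2e^{-\gamma T}V^p$. To see this, use the first bound where $V^p\ge C_pe^{\gamma T}$, and the second elsewhere. It remains to estimate $|\varphi(u)|$ when $V(u)\le R$.

For $0<a\le1$, let $\mathcal B$ be the ball in $\HH^s$ with center $\Pi_Nu$ and radius $a$. The measure $\mu$ has full support, and the centers range over a precompact set. So $\mu(\mathcal B)\ge c(R,N,a)>0$. For $\tu\in\mathcal B$ we have $V(\tu)\le C_R$, and $\rho(u,\tu)\le C_R(a+N^{-\eps})$ by \eqref{rho}. Averaging over $\mathcal B$, we get
\[
|\varphi(u)|\le C_R(a+N^{-\eps})^\alpha[\varphi]+\mu(\mathcal B)^{-1/2}\|\varphi\|_{L^2(\mu)}.
\]
We conclude by taking $a$ small and $N$ large.
\end{proof}

We can now prove (i). Fix $T\ge1$ with $(C_0+3)e^{-\alpha\gamma_1T}\le e^{-\gamma'T}$. Let $\Lambda=C_Te^{\gamma T}$, with $C_T$ from Lemma~\ref{lem:DF}, and put
\[
\|\varphi\|_\Lambda=[\varphi]+\Lambda|\varphi|_* .
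\]
Lemma~\ref{lem:DF}, together with Lemma~\ref{lem:compact} for $\eta=e^{-\gamma T}/\Lambda$, gives
\[
\|P_T\varphi\|_\Lambda\le e^{-\gamma'T}\|\varphi\|_\Lambda+C\|\varphi\|_{L^2(\mu)}.
\]
Suppose that $\int\varphi\,d\mu=0$. We apply this inequality to $P_{jT}\varphi$ and use \eqref{gap}:
\[
\|P_{(j+1)T}\varphi\|_\Lambda\le e^{-\gamma'T}\|P_{jT}\varphi\|_\Lambda+Ce^{-\gamma jT}\|\varphi\|_{L^2(\mu)}.
\]
Since $\gamma'<\gamma$ and $\|\varphi\|_{L^2(\mu)}\lesssim|\varphi|_*$, iteration yields $\|P_{jT}\varphi\|_\Lambda\lesssim e^{-\gamma'jT}\|\varphi\|_\Lambda$. The intermediate times are covered by \eqref{moments}. Thus
\[
|P_t\varphi(\uin)|\lesssim e^{-\gamma't}V(\uin)^p\|\varphi\|_\Lambda\qquad\text{for all }t\ge0 .
\]
If $\varphi$ is $1$-Lipschitz on $\HH^{s_0}$ and $\int\varphi\,d\mu=0$, then $|\varphi|\lesssim V$ and
\[
|\varphi(u)-\varphi(\tu)|\le\big(V(u)+V(\tu)\big)^{1-\alpha}\rho(u,\tu)^\alpha .
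\]
Hence $\|\varphi\|_\Lambda\lesssim1$. This proves (i), with $k=4p$.

Let $\nu$ be any invariant probability measure on $\HH^s$. For bounded Lipschitz $\varphi$ on $\HH^{s_0}$, part (i) and dominated convergence give
\[
\int\varphi\,d\nu=\int P_t\varphi\,d\nu\longrightarrow\int\varphi\,d\mu .
\]
These functions determine the finite-dimensional marginals, so $\nu=\mu$.

\subsection{The exact rate in $L^2(\mu)$}

In view of \eqref{gap}, part (ii) requires only a lower bound. Let $u$ be the solution with initial law $\mu$. Fix $t>0$, write $\lambda_n=in^3-\gamma$, and put
\[
\xi_n=u_n(t)-e^{\lambda_nt}u_n(0)-\sigma\int_0^te^{\lambda_n(t-t')}\,dW_n .
\]
Let $\Omega_R=\{\sup_{[0,t]}V(u)<R\}$. On this event, by \eqref{snf},
\begin{align*}
\xi_n={}&e^{\lambda_nt}G_n(u(0))-G_n(u(t))\\
&+\int_0^te^{\lambda_n(t-t')}\Big[\Big(F_n-\frac{6i|z_n|^2z_n}n\Big)dt'+\sigma\,(DG(u)\,dW)_n\Big].
\end{align*}
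The terms containing $G$, $F$, and $DG$ have mean square bounded in $H^{r_+}\subset H^{-1/2}$. For the cubic term we use $|z_n|^3/|n|\lesssim|u_n|^3/|n|+|G_n|$, together with the bound $\E|u_n(t')|^6\lesssim1$, which holds by invariance. Hence
\[
\sum_{n\ne0}|n|^{-1}\,\E\big[|\xi_n|^2\ind_{\Omega_R}\big]<\infty,
\qquad\text{and so}\qquad\liminf_{n\to\infty}\E\big[|\xi_n|^2\ind_{\Omega_R}\big]=0 .
\]
Each $\xi_n$ is a sum of three Gaussian variables of bounded variance, so $\E|\xi_n|^4\lesssim1$. Since $\PP(\Omega_R)\to1$ as $R\to\infty$, it follows that $\liminf_n\E|\xi_n|^2=0$.

The functions $\varphi_n(u)=u_n$ have mean zero under $\mu$, and their norm in $L^2(\mu)$ does not depend on $n$. They satisfy
\[
\big\|P_t\varphi_n-e^{\lambda_nt}\varphi_n\big\|_{L^2(\mu)}^2\le\E|\xi_n|^2 .
\]
As $|e^{\lambda_nt}|=e^{-\gamma t}$, the norm of $P_t$ on the mean-zero subspace is at least $e^{-\gamma t}$. This completes the proof of Theorem~\ref{thm:main}. \qed

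\end{document}
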